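\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\bq}{\mathbb{Q}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\bh}{\mathbb{H}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\renewcommand{\hom}{\operatorname{Hom}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\trace}{\operatorname{Trace}}

\begin{document}

\title{Homologically trivial symmetry groups of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a finite group $G$ act effectively, locally linearly, and trivially on integral homology on a closed, connected $n$-manifold $M$. We show that $G$ has a nilpotent normal subgroup whose index is bounded in terms of $n$ alone. If $\chi(M)\ne 0$, the subgroup can be chosen to embed in a torus of dimension $n/2$. Nothing is assumed about the fundamental group, Betti numbers, or torsion of $M$.

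For orientable four-manifolds with $\chi(M)\ne0$, we prove the conjecture of Hambleton and Pamuk that $G$ has $p$-rank at most two for every odd prime $p$. If $|G|$ is odd and $\chi(M)\ne 0,3$, then $G$ embeds in $S^1\times S^1$.

The proofs use equivariant cohomology and the module structure of the cohomology of fixed-point sets. The results in arbitrary dimension also use the classification of finite simple groups.
\end{abstract}
\maketitle

\section{Introduction}

Which finite groups can act on a closed manifold $M$ while acting trivially on its homology? On an orientable surface, only the rotation groups of the sphere and the translation groups of the torus can do so. For locally linear actions on a four-manifold with $H_1(M)=0$ and $b_2(M)\ge3$, McCooey~\cite{MM2} confirmed a conjecture of Edmonds~\cite{Actions} by showing that the group must embed in $S^1\times S^1$. Both answers are independent of the size of the homology. McCooey~\cite{MM3} and Hambleton and Pamuk~\cite{HP} went on to ask what survives when $H_1(M)\ne 0$.

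We show that, up to bounded index, such an answer exists for all closed manifolds of any given dimension:

\begin{thm}[Main Theorem]\label{Main}
For each $n$ there is a constant $J(n)$ with the following property. Let $M$ be a closed, connected topological $n$-manifold, and let $G$ be a finite group which acts on $M$ effectively, locally linearly, and trivially on $H_*(M;\bz)$.
\begin{enumerate}
\item $G$ has a nilpotent normal subgroup of index at most $J(n)$, each of whose subgroups can be generated by $J(n)$ elements.
\item If $\chi(M)\ne0$, then $G$ has a normal subgroup $A$ of index at most $J(n)$ which is isomorphic to a subgroup of $(S^1)^{n/2}$. Each Sylow subgroup of $A$ has a fixed point.
\end{enumerate}
\end{thm}

In particular, one constant serves for the finite subgroups of the identity components of the diffeomorphism groups of all closed $n$-manifolds. Every finite group acts freely on some closed $n$-manifold when $n\ge2$, so the following consequence may be viewed as an extension of the classical fact about surfaces.

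\begin{cor}
If a nonabelian finite simple group of order greater than $J(n)$ acts nontrivially and locally linearly on a closed, connected $n$-manifold $M$, then it acts faithfully on $H_*(M;\bz)$.
\end{cor}

In dimension four we obtain exact statements at the odd primes. Part (1) below is the conjecture of Hambleton and Pamuk~\cite{HP}, who proved it for actions with discrete singular set.

\begin{thm}\label{Four}
Let $M$ be a closed, connected, orientable topological four-manifold with $\chi(M)\ne0$, and let $G$ be a finite group which acts on $M$ effectively, locally linearly, and trivially on $H_*(M;\bz)$.
\begin{enumerate}
\item $G$ contains no subgroup $C_p\times C_p\times C_p$ with $p$ an odd prime.
\item If $|G|$ is odd and $\chi(M)\ne3$, then $G$ is isomorphic to a subgroup of $S^1\times S^1$.
\end{enumerate}
\end{thm}

Rational homology cannot replace integral homology in the Main Theorem, because every finite group acts freely on some rational homology three-sphere~\cite{CooperLong}. The examples of~\cite{CPS1} on $T^2\times S^2$ show that ``nilpotent'' cannot be improved to ``abelian'' when $\chi(M)=0$, and even-dimensional spheres show that $n/2$ is optimal. The linear actions of $(C_2)^4$ on $S^4$ and of $C_7\rtimes C_3$ on $\bc P^2$ account for the restrictions in Theorem~\ref{Four}. For groups of even order on four-manifolds, we obtain only what the Main Theorem gives.

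It is asserted in~\cite{MM3} that a group of $2$-rank at most one must be cyclic if $H_1(M)$ is nontrivial and free abelian, $\chi(M)\ne0$, and $b_2(M)\ne0,2$. A counterexample to the collapsing statement behind this is given in~\cite{HP}, and the assertion itself fails. Take the standard action of $S^1\times S^1$ on $S^2\times S^2$. Form an equivariant connected sum of this manifold with itself at two oppositely oriented fixed points, and add a copy of $\bc P^2$ at each of the other two. The result has $H_1=\bz$ and $b_2=\chi=4$, and every finite subgroup of $S^1\times S^1$ acts on it homologically trivially. So the conclusion of Theorem~\ref{Four}(2) is the best possible one. We use no results from~\cite{MM3}.

The Main Theorem is also related to the question of Ghys on Jordan's theorem for diffeomorphism groups. Mundet i Riera~\cite{Mundet} showed that a finite group acting smoothly on a compact manifold with $\chi(M)\ne0$ has an abelian subgroup of bounded index. Ghys's revised conjecture asks for a nilpotent subgroup on any compact manifold. It is treated by Mundet i Riera and S\'aez-Calvo~\cite{MundetSaez} in dimension four, and by Csik\'os, Pyber, and Szab\'o~\cite{CPS2} in general. The bounds in these papers depend on $M$, at least through its homology, and they continue to do so for homologically trivial actions. The homology enters through the rank estimate of Mann and Su~\cite{MannSu}, through the number of isotropy groups and fixed components, and through the prime factors of $\chi(M)$. None of these is bounded in terms of the dimension. The Main Theorem shows that the only dependence on $M$ which is needed is Minkowski's bound for the image of $G$ in $\aut H_*(M;\bz)$.

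Our proofs never estimate the size of the cohomology of a fixed-point set, and never require a spectral sequence to collapse. We use only that the Borel spectral sequence has $n+1$ rows, each built from trivial modules. This bounds the Loewy length of the cohomology of a fixed set, and the number of distinct eigenvalues of a symmetry on it. The idea of studying fixed sets through this filtration appears in~\cite{Assadi} and~\cite[\S4]{MM3}, and Loewy length was used by Carlsson~\cite{Carlsson} to study free actions. The passage from coprime automorphisms of $p$-subgroups to arbitrary groups follows the strategy of~\cite{MundetTurull} and~\cite{CPS2}.

Section~\ref{General} fixes notation and lists the results we quote. Section~\ref{pGroups} bounds the rank of a $p$-subgroup and, when $\chi(M)\ne0$, finds an orbit of bounded size. Section~\ref{Coprime} bounds the order of the automorphism which an element of order prime to $p$ can induce on a $p$-subgroup. The Main Theorem is assembled in Section~\ref{Arbitrary}. Section~\ref{FourSection} proves Theorem~\ref{Four}, and does not use the classification of finite simple groups.

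Throughout, $M$ is a closed, connected topological $n$-manifold, and $G$ is a finite group whose action on $M$ is effective, locally linear, and trivial on $H_*(M;\bz)$. We write $C_m$ for the cyclic group of order $m$. The letter $p$ denotes a prime, and a $p'$-element is one of order prime to $p$.

\section{Background and notation}\label{General}

Let a finite group $\Gamma$ act locally linearly on a closed manifold $X$. We allow such auxiliary manifolds to have components of different dimensions, the largest of which is $\dim X$. For $A\subset\Gamma$, the set $X^A$ is a closed, locally flat submanifold, on which the normalizer of $A$ acts locally linearly. Near a point $x$, the action of $\Gamma_x$ is modeled on an orthogonal representation $T_x$. If $X$ is connected and the action is effective, then $T_x$ is faithful. We use the following facts; see~\cite{Bredon, tomDieck} for those without a reference.

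\begin{enumerate}
\item \emph{The Lefschetz formula.} $\chi(X^g)=\sum(-1)^i\trace(g|H^i(X;\bq))$.
\item \emph{Weights.} Topologically equivalent representations of a group of odd order are linearly equivalent~\cite{HsiangPardon, MadsenRothenberg}. So if $A$ is abelian of odd order, the characters of $A$ occurring in $T_x\otimes\bc$ depend only on the component $F$ of $X^A$ containing $x$. We call them the \emph{weights} along $F$. An element which normalizes $A$ and preserves $F$ permutes them.
\item \emph{The Borel spectral sequence} (BSS). This is the multiplicative spectral sequence $E_2^{ij}=H^i(A;H^j(X))\Rightarrow H_A^{i+j}(X)$. The normalizer of $A$ acts on it, and the centralizer acts on $E_2$ through the coefficients. If $A$ acts freely, then $H_A^*(X)=H^*(X/A)$. If $A\cong C_p$, then $H^*_A(X)\cong H^*_A(X^A)$ in degrees above $\dim X$.
\item \emph{Localization.} If $A$ is an elementary abelian $p$-group and $S$ is the multiplicative set generated by the Bocksteins of the nonzero elements of $H^1(A;\fp)$, then
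$$S^{-1}H^*_A(X;\fp)\cong S^{-1}H^*(A;\fp)\otimes H^*(X^A;\fp).$$
\end{enumerate}

We also need some finite group theory. In (5)--(7), $g$ is a $p'$-element which normalizes a $p$-group $P$.

\begin{enumerate}\setcounter{enumi}{4}
\item If $g$ acts trivially on the Frattini quotient of $P$, or on the factors of an invariant subnormal series, then $g$ centralizes $P$ \cite[5.1.4, 5.3.2]{Gorenstein}.
\item (Thompson) If $p$ is odd and $P\ne1$, then $P$ has a characteristic subgroup $D$, of exponent $p$ and class at most two, on which every nontrivial $p'$-automorphism of $P$ acts nontrivially \cite[5.3.13]{Gorenstein}.
\item (Glauberman) If $P\lan g\ran$ acts on a set on which $P$ is transitive, then $g$ has a fixed point \cite[3.24]{Isaacs}.
\item (Hall) A $p$-group of automorphisms of an abelian $p$-group of rank $r$ can be generated by $r(5r-1)/2$ elements \cite[Lemma 5]{Roseblade}.
\end{enumerate}

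Say that a finite group has \emph{sectional rank} at most $\rho$ if each of its subgroups of prime power order can be generated by $\rho$ elements. This property passes to subgroups and quotients.

\begin{lem}\label{Order}
The order of a finite group is bounded in terms of its exponent $e$ and its sectional rank $\rho$.
\end{lem}

\begin{proof}
Only primes dividing $e$ occur, so it suffices to consider a $p$-group $P$. A maximal abelian normal subgroup $A$ has order at most $e^\rho$. It is its own centralizer, so $P/A$ embeds in $\aut(A)$.
\end{proof}

\section{The cohomology of fixed sets and its consequences for $p$-groups}\label{pGroups}

Fix a prime $p$. For a group $Q$, let $I_Q$ be the augmentation ideal of $\fp[Q]$. For a $Q$-space $X$, let $\ell(Q,X)$ be the least $\ell$ such that $I_Q^\ell$ annihilates $H^*(X;\fp)$, or $\infty$ if there is none. If $|Q|$ is prime to $p$, then $I_Q^2=I_Q$, so $\ell(Q,X)$ is finite only if $Q$ acts trivially on $H^*(X;\fp)$.

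By the Universal Coefficient Theorem, each of $H^j(M;\bz)$ and $H^j(M;\fp)$ is an extension of one trivial $G$-module by another. Thus $\ell(G,M)\le2$, and the $p'$-elements of $G$ act trivially on $H^*(M;\fp)$.

\begin{lem}\label{Loewy}
Let $\Gamma$ act locally linearly on a closed manifold $X$. Let $A\subset\Gamma$ be an elementary abelian $p$-group, and let $Q\subset\Gamma$ centralize $A$. Then
$$\ell(Q,X^A)\le(\dim X+1)\,\ell(Q,X).$$
\end{lem}

\begin{proof}
Put $\ell=\ell(Q,X)$ and $m=\dim X$. Since $Q$ acts on $H^i(A;H^j(X;\fp))$ through the coefficients, $I_Q^\ell$ annihilates every term of the BSS. There are at most $m+1$ nonzero rows, so $I_Q^{(m+1)\ell}$ annihilates $H_A^*(X;\fp)$. The action of $Q$ is $H^*(A;\fp)$-linear. By localization, the same ideal annihilates a nonempty direct sum of copies of $H^*(X^A;\fp)$.
\end{proof}

\begin{lem}\label{Cyclotomic}
Let $h$ be an automorphism of order $p^b>1$ of a finitely generated free abelian group $L$. If $(h-1)^\ell=0$ on $L/pL$, then $\ell\ge p^{b-1}(p-1)$.

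Consequently, if a $p$-group $P$ acts on a closed manifold $X$ with $\ell(P,X)\le \ell$, then its image in $\aut H^*(X;\bq)$ has exponent at most $2\ell$, and is trivial if $\ell<p-1$.
\end{lem}

\begin{proof}
Let $L'$ be the kernel of $\Phi(h)$, where $\Phi$ is the $p^b$-th cyclotomic polynomial. Then $L'$ is a nonzero projective $\bz[x]/(\Phi)$-module, and $L/L'$ is torsion-free. So $L'/pL'$ is a submodule of $L/pL$, and is nonzero and free over $\fp[x]/(x-1)^{p^{b-1}(p-1)}$. This proves the first statement. For the second, take $L=H^*(X;\bz)/\text{torsion}$, and note that $L/pL$ is a subquotient of $H^*(X;\fp)$.
\end{proof}

These two lemmas already give a form of the Hambleton--Pamuk conjecture in every dimension.

\begin{cor}
If $p>2n+3$, then $\chi(M^E)=\chi(M)$ for every elementary abelian $p$-subgroup $E\subset G$. In particular, if $\chi(M)\ne0$, then $E$ has rank at most $n/2$.
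\end{cor}

\begin{proof}
For each $A\subset E$ we have $\ell(E,M^A)\le 2(n+1)<p-1$, so $E$ acts trivially on $H^*(M^A;\bq)$. The Lefschetz formula gives $\chi(M^{\lan A,h\ran})=\chi(M^A)$ for all $h\in E$, and the first claim follows by induction. If $M^E\ne\emptyset$, then $E$ embeds in $O(n)$.
\end{proof}

For arbitrary primes, and with no assumption on $\chi(M)$, we use the exponent method of Browder~\cite{Browder} and Adem~\cite{Adem}.

\begin{prop}\label{Rank}
The sectional rank of $G$ is at most a constant $\rho=\rho(n)$.
\end{prop}

\begin{proof}
Let $E\cong(C_p)^r$ be a subgroup of $G$. For an $E$-space $X$ with no cohomology above degree $n$, let $\widehat H_E^*(X)$ be the Tate hypercohomology of $E$ with coefficients in the integral cochains of $X$, truncated at degree $n$. We estimate the order of the image of $\widehat H^0(E;\bz)=\bz/p^r$ in $\widehat H^0_E(M)$ in two ways.

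In the spectral sequence $\widehat H^i(E;H^j(M;\bz))\Rightarrow\widehat H_E^{i+j}(M)$, the differentials which land in position $(0,0)$ come from subquotients of
$$\widehat H^{-j-1}(E;H^j(M;\bz))=H_j(E;H^j(M;\bz)),\qquad 1\le j\le n.$$
In positive degrees, the homology of $E$ with trivial coefficients is annihilated by $p$, so these groups are annihilated by $p^2$. The image of $\bz/p^r$ therefore has order at least $p^{r-2n}$.

On the other hand, every orbit has an invariant neighborhood which maps equivariantly onto it, and $M/E$ has covering dimension $n$. So $M$ has a finite cover by invariant open sets $U_i$, no $n+2$ of which meet, with equivariant maps $U_i\to E/E_{x_i}$ for certain $x_i\in M$. An invariant partition of unity now gives an equivariant map from $M$ to the $n$-skeleton $K$ of the join of the sets $E/E_{x_i}$. Each $E_{x_i}$ embeds in $O(n)$, so has order at most $p^n$. Hence each cellular cochain group of $K$ is a permutation module whose Tate cohomology is annihilated by $p^n$, and $\widehat H_E^*(K)$ is annihilated by $p^{n(n+1)}$. The map $\bz/p^r\to\widehat H^0_E(M)$ factors through $\widehat H^0_E(K)$. Thus $r\le r_0:=n(n+3)$.

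Now let $P$ be any $p$-subgroup of $G$, and let $A$ be a maximal abelian normal subgroup of $P$. Then $A$ has rank at most $r_0$, and $P/A$ embeds in $\aut(A)$. By Hall's lemma, $P$ can be generated by $r_0+r_0(5r_0-1)/2$ elements.
\end{proof}

Counting orbits shows that a $p$-group has an orbit whose size divides $\chi(X)$. The next result gives a bound which involves neither $p$ nor the value of $\chi(X)$.

\begin{prop}\label{FixedPoint}
There is a function $f(m,\ell,\rho)$ with the following property. Let $P$ be a $p$-group of sectional rank at most $\rho$ which acts locally linearly, but not necessarily effectively, on a closed, connected manifold $X$. If $\dim X\le m$, $\chi(X)\ne0$, and $\ell(P,X)\le\ell$, then some subgroup of index at most $f(m,\ell,\rho)$ has a fixed point.
\end{prop}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. By Lemmas~\ref{Cyclotomic} and~\ref{Order}, the kernel of the action on $H^*(X;\bq)$ has index bounded in terms of $\ell$ and $\rho$. Replace $P$ by this kernel, and then by its image in the homeomorphism group of $X$. If $P$ is now trivial, we are done.

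Otherwise, choose a central subgroup $Z$ of order $p$. The Lefschetz formula gives $\chi(X^Z)=\chi(X)\ne0$, and Lemma~\ref{Loewy} gives $\ell(P,X^Z)\le(m+1)\ell$. As before, the kernel $P_1$ of the action on $H^*(X^Z;\bq)$ has index bounded in terms of $m$, $\ell$, and $\rho$. It preserves every component of $X^Z$. Choose a component $F$ with $\chi(F)\ne0$. Then $\dim F<m$ and $\ell(P_1,F)\le(m+1)\ell$, so the inductive hypothesis applies to the action of $P_1$ on $F$.
\end{proof}

\section{Coprime automorphisms of $p$-subgroups}\label{Coprime}

In this section, cohomology has coefficients in an algebraic closure $k$ of $\fp$ unless otherwise indicated. We begin with an observation about eigenvalues.

\begin{lem}\label{Eigen}
Let $g$ be a $p'$-element which normalizes a $p$-group $P$, and let $V$ be a finite-dimensional $k[P\lan g\ran]$-module on which $g$ acts trivially. Then every eigenvalue of $g$ on $H^i(P;V)$ is an eigenvalue of $g$ on $H^i(P;k)$.
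\end{lem}

\begin{proof}
The submodules $I_P^jV$ form a finite filtration of $V$, and both $P$ and $g$ act trivially on its quotients. Apply the long exact cohomology sequences.
\end{proof}

For free actions, the idea of comparing the characters which must cancel in the BSS is taken from~\cite{CPS2}. The form we need makes no reference to Betti numbers.

\begin{lem}\label{Free}
There is an integer $e_0=e_0(n,\rho)$ with the following property. Let $p$ be odd, let $E$ be an elementary abelian $p$-group of rank at most $\rho$, and let $g$ be a $p'$-element. Suppose $E\rtimes\lan g\ran$ acts on a nonempty closed manifold $X$ of dimension at most $n$, with $E$ acting freely and $g$ acting trivially on $H^*(X)$. Then $g^{e_0}$ centralizes $E$.
\end{lem}

\begin{proof}
Let $CX$ be the cone on $X$. For $N>n$ we have $H_E^N(X)=0$, so $H^N_E(CX,X)\to H^N_E(CX)=H^N(E)$ is onto. The BSS of the pair has $E_2^{ij}=H^i(E;\widetilde H^{j-1}(X))$, which vanishes for $j=0$. By Lemma~\ref{Eigen},
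\begin{equation}\label{Drop}
\begin{gathered}
\text{for $N>n$, every eigenvalue of $g$ on $H^N(E)$}\\
\text{also occurs on $H^i(E)$ for some $i<N$.}
\end{gathered}
\end{equation}

Choose a basis $s_1,\dots,s_d$ of $H^1(E)$ consisting of eigenvectors of $g$, with eigenvalues $\lambda_1,\dots,\lambda_d$. Extend the Bockstein $k$-linearly, and let $x_i$ be the image of $s_i$. Then $H^*(E)=\bigwedge[s_1,\dots,s_d]\otimes k[x_1,\dots,x_d]$. A monomial $\mu=\prod s_i^{\epsilon_i}x_i^{a_i}$ has eigenvalue $\lambda^{v(\mu)}$, where $v(\mu)=(\epsilon_i+a_i)\in\bz^d$ and $\lambda^v=\prod\lambda_i^{v_i}$.

Put $N_0=n+\rho+2$. Let $R\subset\bz^d$ be the subgroup generated by those $v$ for which $\lambda^v=1$ and $\sum|v_i|\le2N_0$. We claim that $R$ has finite index. If it does not, there is a nonzero homomorphism $w(v)=\sum w_iv_i$ from $\bz^d$ to $\br$ which vanishes on $R$. After rescaling $w$, possibly by a negative number, and renumbering, we may assume that $w_1=\max w_i=1$. Set
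$$\phi(\mu)=w(v(\mu))-\tfrac12\deg\mu=\sum\epsilon_i(w_i-\tfrac12)+\sum a_i(w_i-1).$$
For every $j\ge0$, the monomial $\mu=x_1^j\prod_{w_i>1/2}s_i$ maximizes $\phi$. Choose $j$ so that $n<\deg\mu\le N_0$. By~\eqref{Drop}, some monomial $\mu'$ of smaller degree has the same eigenvalue. Then $v(\mu)-v(\mu')\in R$, and so $\phi(\mu')>\phi(\mu)$. This contradiction proves the claim.

By Hadamard's inequality, the index of $R$ is at most $(2N_0)^\rho$. Every $\lambda_i$ is a root of unity of order dividing this index, so we may take $e_0=((2N_0)^\rho)!$.
\end{proof}

In general, $M$ may have arbitrarily many isotropy groups and fixed components. The key point below is that $g$ nevertheless permutes the deepest components in cycles of bounded length, once we pass to orbits under the $p$-group. Their Thom classes are linearly independent, as in the work of Duflot~\cite{Duflot}, and they lie in a degree where $g$ has few eigenvalues.

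\begin{prop}\label{Automizer}
There is an integer $e=e(n)$ such that, for every prime $p$, if a $p'$-element $g\in G$ normalizes a $p$-subgroup $P\subset G$, then $g^e$ centralizes $P$.
\end{prop}

\begin{proof}
Let $\rho=\rho(n)$ be given by Proposition~\ref{Rank}. The Frattini quotient of $P$ has rank at most $\rho$, so the exponent $|GL_\rho(\fp)|$ works for any one prime $p$. We may therefore assume that $p>n+1$. By Thompson's theorem, it suffices to show that a bounded power of $g$ centralizes a $g$-invariant subgroup $D\subset P$ of exponent $p$ and class at most two. Both $Z(D)$ and $D/Z(D)$ are elementary abelian of rank at most $\rho$. The spectral sequence of this central extension gives
$$\sum_{i\le n}\dim H^i(D)\le b:=\binom{n+2\rho}{n}.$$
By Lemma~\ref{Eigen} and the BSS, $g$ has at most $b$ distinct eigenvalues on $H^c_D(M)$ for each $c\le n$.

\emph{Step 1: An invariant component.} Let $A$ be an isotropy group of the $D$-action of largest possible order, and let $F$ be a component of $M^A$, of codimension $c$. The group $A$ embeds in $O(n)$, and its irreducible complex representations have degrees which are powers of $p>n$. So $A$ is abelian, and hence elementary abelian. Every point of $M^A$ has isotropy group exactly $A$ in $D$. It follows that any two translates of $F$ under $D\lan g\ran$ are equal or disjoint.

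A local orientation of the normal direction to $F$ at a point $x$ determines a local $A$-equivariant Thom class. Its restriction to $x$ is the Euler class in $H^c(A)$ of the normal representation. This is a product of Bocksteins of nonzero elements of $H^1(A;\fp)$, so it is nonzero. It changes sign with the local orientation, and it is constant when the orientation is continued along a path in $F$. Since $p$ is odd, $F$ is normally orientable.

The translates of $F$ fall into $D$-orbits. Let $O_1,\dots,O_m$ be the unions of the translates in these orbits. They are permuted cyclically by $g$, so $m$ is prime to $p$. By the Thom isomorphism, $H^j(M,M-O_i)$ vanishes for $j<c$, and $H^c(M,M-O_i)$ is a sum of lines, one for each component of $O_i$. The $p$-group $D$ permutes these lines transitively, so
$$H^c_D(M,M-O_i)=H^c(M,M-O_i)^D$$
is one-dimensional. Let $\tau_i\in H^c_D(M)$ be the image of a generator. At a point $x\in O_i$, the class $\tau_i$ restricts to a nonzero multiple of the Euler class in $H^c(D_x)$, while $\tau_j$ restricts to zero for $j\ne i$. Hence $\tau_1,\dots,\tau_m$ are linearly independent.

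The element $g$ permutes the lines $k\tau_i$ cyclically, so its characteristic polynomial on their span is $T^m-a$ for some $a\ne0$. This has $m$ distinct roots, and therefore $m\le b$. By Glauberman's lemma, $g^m$ preserves some $D$-translate of $F$. After replacing $F$ by this translate and $A$ by the corresponding conjugate, we may assume that $g^m$ preserves $F$.

\emph{Step 2: The isotropy group.} The element $g^m$ now normalizes $A$ and permutes the weights along $F$. There are at most $n$ weights, and they generate the character group of $A$. Thus $h_1=g^{m\cdot n!}$ centralizes $A$. By Lemma~\ref{Loewy}, $\ell(\lan h_1\ran,M^A)$ is finite, so $h_1$ acts trivially on $H^*(M^A)$.

\emph{Step 3: Its normalizer.} Let $N=N_D(A)$. The group $\overline N=N/A$ acts freely on $M^A$. Let $Z$ be its center; both $Z$ and $\overline N/Z$ are elementary abelian of rank at most $\rho$. By Lemma~\ref{Free}, $h_2=h_1^{e_0}$ centralizes $Z$. So $h_2$ acts trivially on the BSS for the action of $Z$ on $M^A$. Having order prime to $p$, it acts trivially on $H^*(M^A/Z)$. Apply Lemma~\ref{Free} again, to the free action of $\overline N/Z$ on the closed manifold $M^A/Z$. We find that $h_3=h_2^{e_0}$ centralizes $\overline N/Z$. Thus $h_3$ acts trivially on $A$, $Z$, and $\overline N/Z$, and so it centralizes $N$.

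\emph{Step 4: The whole group.} Since $N\supset Z(D)\supset[D,D]$, the subgroup $N$ is normal in $D$. Also $C_D(N)\subset C_D(A)\subset N$. Let $\alpha$ be the automorphism of $D$ induced by $h_3$. For $d\in D$ and $y\in N$,
$$\alpha(d)\,y\,\alpha(d)^{-1}=\alpha(dyd^{-1})=dyd^{-1},$$
so $d^{-1}\alpha(d)\in C_D(N)\subset N$. Hence $\alpha$ is trivial on $D/N$ as well as on $N$, and $h_3$ centralizes $D$.

We may therefore take $e=b!\,n!\,e_0^2\prod_{p\le n+1}|GL_\rho(\fp)|$.
\end{proof}

\section{Arbitrary finite groups}\label{Arbitrary}

The following statement is a version of the Reduction Theorem of~\cite{CPS2}; see also~\cite{MundetTurull}. We include a short proof. As usual, $F(\Gamma)$ is the Fitting subgroup of $\Gamma$, and $E(\Gamma)$ is the product of its subnormal quasisimple subgroups. Recall that $F(\Gamma)E(\Gamma)$ contains its own centralizer~\cite[Ch.~9]{Isaacs}, and that $F(\Gamma)$ is the intersection of the centralizers of the chief factors of $\Gamma$.

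\begin{prop}\label{Reduction}
Let $\Gamma$ be a finite group of sectional rank at most $\rho$. Suppose that for every prime $p$, whenever a $p'$-element $g$ normalizes a $p$-subgroup, $g^e$ centralizes it. Then the index of $F(\Gamma)$ is bounded in terms of $\rho$ and $e$.
\end{prop}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of $\rho$ and $e$. The hypotheses pass to subgroups. They also pass to quotients. Indeed, let $\bar g$ be a $p'$-element normalizing a $p$-subgroup $\overline P$ of a quotient, and let $P$ be a Sylow $p$-subgroup of the preimage of $\overline P$. By the Frattini argument, $\bar g$ lifts to an element which normalizes $P$. The $p'$-part of this element is again a lift of $\bar g$, and its $e$-th power centralizes $P$.

Only finitely many nonabelian simple groups satisfy the hypotheses. By the classification, we need only consider alternating groups and groups of Lie type. For an odd prime $q$, the alternating group $A_q$ contains a Frobenius group $C_q\rtimes C_{(q-1)/2}$, so the alternating groups which occur have bounded degree. A group of Lie type of large rank has a large alternating group as a section of its Weyl group, so only finitely many Lie types occur. Let $U\rtimes H$ be a Borel subgroup of a simple group of Lie type in characteristic $p$. The $p'$-group $H$ acts faithfully on the $p$-group $U$. So its exponent divides $e$, and its order is bounded by Lemma~\ref{Order}. For each Lie type, $|H|$ tends to infinity with the size of the field. This proves the assertion.

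A direct product of $t$ nonabelian simple groups contains $(C_2)^t$. So any such product which is a section of $\Gamma$ has $t\le\rho$, and has bounded order. Since Schur multipliers are finite, $|E(\overline\Gamma)|$ is bounded for every quotient $\overline\Gamma$ of $\Gamma$.

Let $V$ be a chief factor of $\Gamma$, and put $\overline\Gamma=\Gamma/C_\Gamma(V)$. We claim that $|\overline\Gamma|$ is bounded. If $V$ is nonabelian, this holds because $|V|$ is bounded. Otherwise $V$ is a faithful irreducible $\fp[\overline\Gamma]$-module for some $p$. Then $\overline\Gamma$ has no nontrivial normal $p$-subgroup, so $F(\overline\Gamma)$ has order prime to $p$. Apply the hypothesis to a quotient of $\Gamma$ in which $V$ is a normal subgroup. It shows that every $p'$-element of $\overline\Gamma$ has order dividing $e$. By Lemma~\ref{Order}, $|F(\overline\Gamma)|$ is bounded. So $F(\overline\Gamma)E(\overline\Gamma)$ is a normal subgroup of bounded order which contains its centralizer, and the claim follows.

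Thus $\Gamma/F(\Gamma)$ embeds in a product of groups of bounded order. It has bounded exponent, and hence bounded order by Lemma~\ref{Order}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Propositions~\ref{Rank}, \ref{Automizer}, and~\ref{Reduction}, the index of the nilpotent normal subgroup $F(G)$ is bounded in terms of $n$. Each subgroup of $F(G)$ is the direct product of its Sylow subgroups, so can be generated by $\rho(n)$ elements. This proves (1).

Suppose $\chi(M)\ne0$, so that $n$ is even. Let $P_p$ be the Sylow $p$-subgroup of $F(G)$. By Proposition~\ref{FixedPoint}, a subgroup of index at most $f(n,2,\rho(n))$ in $P_p$ fixes a point, and so embeds in $O(n)$. By Jordan's theorem, a finite subgroup of $O(n)$ has a subgroup which lies in a maximal torus and has index bounded in terms of $n$. Hence there is a constant $c=c(n)$ such that each $P_p$ has a subgroup $B_p$ of index at most $c$ which fixes a point and embeds in $(S^1)^{n/2}$.

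This index is a power of $p$, so $B_p=P_p$ when $p>c$. Therefore $B=\prod B_p$ has index at most $c^c$ in $F(G)$. Its factors have coprime orders, so $B$ embeds in $(S^1)^{n/2}$. The intersection $A$ of the conjugates of $B$ in $G$ has the properties required in (2).
\end{proof}

\section{Four-manifolds}\label{FourSection}

From now on, $M$ is an oriented four-manifold with $\chi(M)\ne0$, and $p$ is odd. Coefficients are integral unless otherwise indicated. By Poincar\'e duality, $G$ acts trivially on $H^*(M)$. It may act nontrivially on $H^2(M;\fp)$ when $H_1(M)$ has torsion, and this is the source of the difficulty at $p=3$.

Let $C\subset G$ have order $p$, and put $F=M^C$. Then $F$ consists of points and orientable surfaces, and $\chi(F)=\chi(M)\ne0$. Let $t$ generate $H^2(C)$. Restriction to $F$ gives isomorphisms
\begin{align*}
W:=H^5_C(M)&\cong H^1(F;\fp)\,t^2,\\
V:=H^6_C(M)&\cong H^0(F;\fp)\,t^3\oplus H^2(F;\fp)\,t^2,
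\end{align*}
which are equivariant for the normalizer of $C$. The BSS has five rows, but only two steps are needed to trivialize the action on $W$:

\begin{lem}\label{Odd}
If $h\in G$ centralizes $C$, then $(h-1)^2=0$ on $H^1(F;\fp)$.
\end{lem}

\begin{proof}
Let $S^*$ be the singular cochain complex of $M$. Define a $G$-invariant subcomplex $K$ by taking all cochains in degrees $0$ and $1$, the cocycles which represent torsion classes in degree $2$, and zero in higher degrees. Put $K'=S^*/K$. Both $K$ and $K'$ are complexes of torsion-free groups, and there is an exact sequence of hypercohomology groups
$$\bh^5(C;K)\to W\to\bh^5(C;K').$$
It suffices to show that $h$ acts trivially on the two outer terms.

The cohomology of $K'$ consists of $H^2(M)/\text{torsion}$, $H^3(M)$, and $H^4(M)$, in degrees $2$, $3$, and $4$. The cohomology of $C$ with trivial, torsion-free coefficients vanishes in odd degrees. So $\bh^5(C;K')$ is a subquotient of $H^2(C;H^3(M))$, on which $h$ acts trivially.

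The complex $K\otimes\bq$ has cohomology only in degrees $0$ and $1$, so $\bh^5(C;K)\cong\bh^4(C;K\otimes\bq/\bz)$. Since $H^2(K)$ is finite, $K\otimes\bq/\bz$ also has cohomology only in degrees $0$ and $1$. Since $K'$ vanishes in those degrees, the two groups are $\bq/\bz$ and $H^1(M;\bq/\bz)=\hom(H_1(M),\bq/\bz)$. Now $H^4(C;\bq/\bz)=0$. So $\bh^5(C;K)$ is a subquotient of $H^3(C;\hom(H_1(M),\bq/\bz))$, on which $h$ acts trivially.
\end{proof}

The BSS filters $V$ as $V_0\subset V_2\subset V_3\subset V$, with successive quotients
$$E_\infty^{6,0},\quad E_\infty^{4,2},\quad E_\infty^{3,3},\quad E_\infty^{2,4};$$
the term $E_2^{5,1}$ is zero. The subspace $V_0$ is the line spanned by $t^3$. For $x\in F$, the equivariant Thom class $\tau_x\in H_C^4(M)$ restricts to a generator of $H^4(M)$. So $V=V_3\oplus\fp\, t\tau_x$. The restriction of $\tau_x$ to $F$ is supported on the component containing $x$.

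We also have
\begin{equation}\label{Middle}
\dim V_2/V_0\ge\chi(M)-2.
\end{equation}
To see this, let $\Lambda$ be the kernel of $d_2\colon H^2(M)\to H^2(C;H^1(M))\cong\fp^{\,b_1(M)}$. It consists of permanent cocycles, because $H^3(C)=0$. The intersection form of $M$ is unimodular, so its mod $p$ reduction has rank at least $b_2(M)-2b_1(M)=\chi(M)-2$ on $\Lambda$. Suppose $u\in\Lambda$ and $t^2u=0$ in $E^{4,2}_\infty$. Then for all $u'\in\Lambda$ we have $t^2uu'=0$ in $E_\infty^{4,4}\subset H^4(C;H^4(M))\cong\fp$. So $u$ lies in the radical of this form on $\Lambda$, which proves~\eqref{Middle}.

\begin{lem}\label{Components}
Let $h\in G$ be an element of $p$-power order which centralizes $C$. Then $h$ preserves every component of $F$, unless $p=3$ and $F$ consists of three points.
\end{lem}

\begin{proof}
Suppose $h$ moves a component. It acts trivially on the four quotients of the filtration, so $(h-1)^4V=0$. An orbit of $p^a$ components gives a Jordan block of size $p^a$ in $H^0(F;\fp)$. Thus $p=3$, and every orbit has length one or three.

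Put $N=(h-1)^2$. Then $NV_3\subset V_0$, so $\dim NV\le2$. The space $V$ is a direct sum over the orbits of components. The rank of $N$ on a summand is zero for an invariant component, one for an orbit of three points, and two for an orbit of three surfaces.

Suppose some component $F_0$ is invariant, and take $x\in F_0$. Then $N(t\tau_x)=0$, so $NV=NV_3\subset V_0$. This is impossible: $NV$ is nonzero and its elements vanish on $F_0$, while $t^3$ does not.

So $F$ consists of three points, six points, or three surfaces permuted cyclically. In the last case the surfaces are spheres, by Lemma~\ref{Odd}. In the last two cases, therefore, $\dim V=\chi(M)=6$ and $h-1$ has rank four on $V$. But~\eqref{Middle} then forces $V_2=V_3$. So $(h-1)V_3\subset V_0$, and $h-1$ has rank at most two. Only the case of three points remains.
\end{proof}

\begin{prop}\label{FourP}
Let $P\subset G$ be a $p$-group, and let $C\subset P$ be central of order $p$. Unless $M^C$ consists of three points, $P$ is abelian of rank at most two.
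\end{prop}

\begin{proof}
Choose a component $Y$ of $F=M^C$ with $\chi(Y)\ne0$. By Lemma~\ref{Components}, it is $P$-invariant. If $Y$ is a point or a sphere, then $P$ has a fixed point on $Y$, since $p$ does not divide $\chi(Y)$. In that case $P$ is a subgroup of odd order of $O(4)$, and so lies in a maximal torus.

Suppose that $Y$ has genus at least two. Let $P_Y$ be the kernel of the action on $Y$. It acts faithfully on a normal plane, so it is cyclic, and its nontrivial weights along $Y$ are a faithful character and its inverse. The group $P$ permutes these two weights and has odd order, so $P_Y$ is central. It remains to show that $P/P_Y$ is cyclic.

Let $h\in P/P_Y$ have order $p$, and let $\pi\colon Y\to Y/\lan h\ran$ be the projection onto the quotient surface, of genus $\gamma$. Let $\pi_!$ be the transfer. On $H^1(Y;\fp)$, Lemma~\ref{Odd} gives
$$\pi^*\pi_!=1+h+\dots+h^{p-1}=(h-1)^{p-1}=0.$$
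The maps $\pi^*$ and $\pi_!$ are adjoint under Poincar\'e duality. So $\pi^*\pi_!$ has rank at least $2\gamma-2\kappa$, where $\kappa$ is the dimension of the kernel of $\pi^*$ on first cohomology mod $p$. If $\pi$ were unbranched, we would have $\kappa=1$ and $\gamma\ge2$, a contradiction. So $\pi$ is branched, $\kappa=0$, and $\gamma=0$.

Thus no element of order $p$ in $P/P_Y$ fixes a nonzero vector of $H^1(Y;\bc)$. Every irreducible representation of $C_p\times C_p$ has a nontrivial kernel, so $P/P_Y$ contains no $C_p\times C_p$. Since $p$ is odd, it is cyclic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Four}(1)]
Suppose $G$ contains $P\cong(C_p)^3$. By Proposition~\ref{FourP}, every subgroup of order $p$ in $P$ fixes exactly three points. The group $P$ permutes such a triple, so a subgroup of index at most three has a fixed point. This subgroup contains $C_p\times C_p$. In a four-dimensional real representation of $C_p\times C_p$, some element of order $p$ fixes a plane. This contradicts the finiteness of its fixed set.
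\end{proof}

For part (2), two families of nonabelian groups remain to be considered.

\begin{prop}\label{FourMixed}
Let $P\subset G$ be $C_p$ or $C_p\times C_p$. Suppose that a $p'$-element $g\in G$ of odd order normalizes $P$, and acts on it irreducibly and nontrivially. Then $\chi(M)=3$.
\end{prop}

\begin{proof}
First let $P=C$ have order $p$, so that $g$ multiplies $t$ by some $\lambda\in\fp^\times$ of odd order at least three. The element $g$ preserves no component of $F$. Otherwise it would permute the nontrivial weights along that component. These would then include an orbit of length at least three, together with the disjoint orbit of inverse weights, whereas there are at most four weights.

On the four quotients of the filtration of $V$, the element $g$ acts by the scalars $\lambda^3$, $\lambda^2$, $\lambda^2$, and $\lambda$. Hence it has at most three distinct eigenvalues on $V$, and $\lambda^3$ has multiplicity one. Now consider the summand $H^0(F;\fp)t^3$. An orbit of $m$ components contributes the $m$ distinct eigenvalues $\lambda^3\zeta$, with $\zeta^m=1$. So there is a single orbit, and its length, which is odd and greater than one, is three. It follows that $\lambda$ is a cube root of unity. If the three components were surfaces, $H^2(F;\fp)t^2$ would contribute the eigenvalue $\lambda^3$ a second time. So they are points, and $\chi(M)=3$.

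Now let $P\cong C_p\times C_p$. Since $|GL_2(\mathbb F_3)|=48$, we have $p\ge5$. Let $C\subset P$ have order $p$. By Lemmas~\ref{Components}, \ref{Odd}, and~\ref{Cyclotomic}, $P$ preserves each component of $M^C$ and acts trivially on its rational cohomology. The set $M^P$ is finite, and the Lefschetz formula shows that it has $\chi(M)$ points. The formula also shows that a surface in $M^C$ which meets $M^P$ is a sphere containing exactly two of these points.

At each $x\in M^P$, the representation $T_x$ is a sum of two planes, on which $P$ acts by independent characters. So $x$ lies on exactly two of the spheres which arise as $C$ varies, and there are $\chi(M)$ such spheres altogether. Orient each sphere $\Sigma$, and let $\tau_\Sigma\in H^2_P(M)$ be its Thom class. Let $U$ be the image of the restriction
$$H_P^2(M)\to H^2_P(M^P)=\bigoplus_{x\in M^P}H^2(P).$$
At a point $x$, the classes of the two spheres through $x$ restrict to a basis of $H^2(P)\cong\fp^2$, and the others restrict to zero. So the $\tau_\Sigma$ have linearly independent images in $U$.

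The element $g$ permutes these images up to sign. It preserves none of the spheres, since it normalizes no subgroup of order $p$. An orbit of $m\ge3$ spheres contributes at least $m-1$ eigenvalues different from $1$. On the other hand, $H^1(P;H^1(M))=0$, so $H^2_P(M)$ is an extension of a subgroup of $H^2(M)$ by $H^2(P)$. Hence $g$ has at most two eigenvalues different from $1$ on $U$, counted with multiplicity. There is therefore a single orbit, of three spheres, and $\chi(M)=3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Four}(2)]
Suppose $|G|$ is odd and $\chi(M)\ne0,3$. No element fixes exactly three points, so Proposition~\ref{FourP} shows that every Sylow subgroup of $G$ is abelian of rank at most two. If $G$ were nonabelian, it would contain a minimal nonabelian subgroup whose order is not a prime power. By the theorem of Miller and Moreno~\cite{MillerMoreno}, such a group has the form $P\rtimes\lan g\ran$, where $P$ is an elementary abelian $p$-group and $g$ is a $p'$-element acting irreducibly and nontrivially on $P$. Here $P$ has rank at most two, so Proposition~\ref{FourMixed} excludes this. Hence $G$ is abelian of rank at most two, and it embeds in $S^1\times S^1$.
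\end{proof}

\end{document}
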